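\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\D}{\mathbf D}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\Rem}{\mathcal R}
\newcommand{\ta}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fr}{\mathfrak r}
\newcommand{\pa}{\partial}

\begin{document}
\title[Water waves with dry regions]{Global solutions and the global-in-time shallow water limit of the 3D gravity water wave equations with dry regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
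We study the three-dimensional gravity water wave equations over a flat bottom when the fluid has finite volume, so that the depth vanishes on a moving shoreline and beyond it. The square root of the depth is assumed smooth, so the surface meets the bottom tangentially. First, we couple a symmetric hyperbolic structure to a degenerate elliptic one and obtain energy estimates that depend neither on a lower bound for the depth nor on the shallowness parameter $\mu$. They give local well-posedness for data of any size. Second, for a thin layer with a uniformly convex velocity potential, which may be large, we prove that the solution is global and spreads linearly in time. Third, we prove convergence to the Saint-Venant equations with dry regions at the rate $\mu$. The convergence is uniform on $0\le t<\infty$ for the spreading solutions, and holds on any interval of smooth Saint-Venant flow for general data. No symmetry is assumed.
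\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider an irrotational flow of an ideal incompressible fluid under gravity, occupying the region
$$\Omega_t=\{(x,x_3):\ x\in\R^2,\ 0<x_3<h(t,x)\}.$$
In dimensionless variables, the depth $h\ge0$ and the velocity potential $\Phi$ obey the water wave equations (\textbf{WW}):
\begin{equation}\label{WW}
\begin{cases}
\mu\Delta\Phi+\pa_3^2\Phi=0&\text{in }\Omega_t,\\
\pa_3\Phi=0&\text{on }x_3=0,\\
h_t+u\cdot\nabla h=w,\quad \Phi_t+\frac12(|u|^2+\mu w^2)+h=0&\text{on }x_3=h.
\end{cases}
\end{equation}
Here $\nabla$, $\dv$ and $\Delta$ act in the two horizontal variables, and $u=\nabla\Phi$, $w=\mu^{-1}\pa_3\Phi$ are the horizontal and vertical velocities. The parameter $\mu\in(0,1]$ is the square of the aspect ratio, and $\mu=1$ gives the unscaled equations. With the pressure $p=-\Phi_t-\frac12(|u|^2+\mu w^2)-x_3$, which vanishes on the surface, one has the Euler equations
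\begin{equation}\label{Euler}
(\pa_t+u\cdot\nabla+w\pa_3)u+\nabla p=0,\qquad \mu(\pa_t+u\cdot\nabla+w\pa_3)w+\pa_3p=-1 .
\end{equation}
The data are the initial depth and the initial value of the surface potential $\psi=\Phi|_{x_3=h}$.

The formal limit $\mu\to0$ is the Saint-Venant system $h_t+\dv(hu)=0$, $u_t+u\cdot\nabla u+\nabla h=0$. It is the system of isentropic gas dynamics with $\gamma=2$, and a dry region is a vacuum. In the variable $\varphi=\sqrt h$ of Makino--Ukai--Kawashima \cite{MUK} it reads
\begin{equation}\label{SV}
\varphi_t+u\cdot\nabla\varphi+\tfrac12\varphi\dv u=0,\qquad u_t+u\cdot\nabla u+2\varphi\nabla\varphi=0,
\end{equation}
which is symmetric hyperbolic in $(2\varphi,u)$, whether or not $\varphi$ vanishes.

When the depth is bounded below, the theory of \eqref{WW} is well developed. Local well-posedness is due to Wu \cite{Wu99} in infinite depth and to Lannes \cite{La05} in finite depth; see also \cite{ABZ14,ABZ18}. Global solutions near the state of rest were constructed by Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu11}, and above a flat bottom by Wang \cite{XW}. In these works the fluid has infinite volume. The limit $\mu\to0$ was justified by Ovsjannikov \cite{Ov} and Kano--Nishida \cite{KN} for analytic data, and by Alvarez-Samaniego--Lannes \cite{AL} and Iguchi \cite{Ig} in Sobolev spaces. These justifications hold on bounded time intervals and require $\inf h>0$; see the monograph \cite{La13}.

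Much less is known when the depth vanishes. For a small positive contact angle, de Poyferr\'e \cite{dP} proved a priori estimates, and Ming--Wang \cite{MW} proved local well-posedness for two-dimensional flows with surface tension. Lannes--M\'etivier \cite{LM} solved the shoreline problem locally in time for the one-dimensional Saint-Venant and Green--Naghdi models. For bounded fluid bodies without gravity there are global affine motions; see Sideris \cite{Si}. This leaves three questions.
\begin{itemize}
\item Is \eqref{WW} well-posed in three dimensions for some class of data with a shoreline?
\item Can a body of water with a shoreline remain smooth for all time?
\item Is the Saint-Venant system, which is routinely used to compute the wetting of dry ground, the limit of \eqref{WW} in the presence of dry regions?
\end{itemize}
We answer all three affirmatively for shorelines at which $\sqrt h$ is smooth. To our knowledge, these are the first global solutions of \eqref{WW} with finite volume that arise from general nonsymmetric data, and this is the first justification of the shallow water limit with dry regions.

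The method comes from compressible flow. Serre \cite{Se} and Grassin \cite{Gr} showed that a small gas with an expanding velocity stays smooth for all time. Xin--Zhu \cite{XZ} extended this to degenerate viscosities, and Geng--Li--Zhu \cite{GLZ} proved the corresponding inviscid limit for arbitrarily large time. For related results with a free boundary, see \cite{HJ,HXY}. The idea of \cite{GLZ} has three parts:
\begin{itemize}
\item compare the flow with an expanding solution of the Burgers equation;
\item use powers of the density to write the equations as a symmetric hyperbolic system coupled to a degenerate elliptic operator;
\item choose an energy whose weights depend on time and on the small parameter, and which allows the highest derivatives to be large.
\end{itemize}
We carry this idea over to \eqref{WW}, with the depth in place of the density and $\mu$ in place of the viscosity. There is now no dissipation, and the elliptic operator enters through a constraint. In the variable $z=x_3/h$, Laplace's equation takes the form
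$$\pa_z^2\Phi+\underbrace{\mu h^2\Delta\Phi}_{\text{degenerate in $\mu$ and in $h$}}+\dots=0 .$$
Its ellipticity is lost at the shoreline, as $\mu\to0$, and as the spreading layer thins. Our estimates are uniform in all three respects.

\section{Main results}

Let $\mathcal S=\R^2\times(0,1)$, with vertical variable $z$. We write
$$|f|_k=\|f\|_{H^k(\R^2)},\qquad \|f\|_k=\Big(\int_0^1|f(\cdot,z)|_k^2\,dz\Big)^{\frac12},\qquad f^s=f|_{z=1},\qquad \int f=\int_{\mathcal S}f .$$
All derivatives $\pa^\alpha$ are horizontal. The \emph{wet set} is $\{(t,x):h>0\}$, and the \emph{dry set} is its complement.

\subsection{Regular solutions}
We fix $\varkappa\in\{0,1\}$ and take initial data
\begin{equation}\label{data}
h|_{t=0}=\varphi_0^2,\quad \psi|_{t=0}=\psi_0,\qquad 0\le\varphi_0\in C_c^\infty(\R^2),\quad \theta_0:=\psi_0-\tfrac\varkappa2|x|^2\in C_c^\infty(\R^2).
\end{equation}
The value of $\varkappa$ only prescribes $\psi_0$ far out in the dry region.

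\begin{definition}\label{def}{\bf(Regular solution)}
A regular solution on $[0,T]$ consists of smooth functions $\varphi(t,x)\ge0$, $\psi(t,x)$ and $\chi(t,x,z)$, $0\le z\le1$, with $\chi^s=0$ and the following properties.
\begin{itemize}
\item[(A)] $\varphi$ and $\psi-\frac{\varkappa|x|^2}{2(1+t)}$ have compact support in $[0,T]\times\R^2$.
\item[(B)] Over the wet set, $h=\varphi^2$ and $\Phi(t,x,zh)=\psi+\mu h^2\chi$ solve \eqref{WW}.
\item[(C)] In the interior of the dry set, $\psi_t+\frac12|\nabla\psi|^2=0$ and $\chi=\frac12(1-z^2)\Delta\psi$.
\end{itemize}
\end{definition}

On the dry set we put $u=\nabla\psi$. Condition (C) says that $u$ solves the Burgers equation there, as in the definition of regular solutions in \cite{GLZ}.

\begin{theorem}\label{thL}{\bf(Local well-posedness)}
For every $\mu\in(0,1]$ and all data \eqref{data}, there is a unique regular solution on a maximal interval $[0,T^*)$, with $T^*>0$.
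\end{theorem}

\subsection{Global-in-time uniform estimates}
For $\varkappa=1$, define the profiles
\begin{equation}\label{prof}
\phi(t,y)=(1+t)\varphi(t,x),\quad U(t,y,z)=(1+t)\big(u(t,x,zh)-y\big),\quad x=(1+t)y .
\end{equation}

\begin{theorem}\label{thG}{\bf(Global solutions)}
Let $\varkappa=1$, and assume that
\begin{itemize}
\item[$(\rm A_1)$] $\nabla^2\psi_0\ge\kappa\,\mathbb I_2$ on $\R^2$ for some $\kappa>0$;
\item[$(\rm A_2)$] $|\varphi_0|_{20}\le\epsilon_0$, where $\epsilon_0>0$ is a constant depending only on $\psi_0$.
\end{itemize}
Then $T^*=\infty$ for every $\mu\in(0,1]$, and $-\pa_3p\ge\frac12$ on the surface. There is $\phi_\infty\in C_c^\infty(\R^2)$, depending on $\mu$, such that for all $k\ge0$ and $t\ge0$,
\begin{equation}\label{unif}
|\phi(t)|_k+\sup_z|U(t)|_k+(1+t)|\phi(t)-\phi_\infty|_k\le C_k .
\end{equation}
The constants $C_k$ depend on $k$ and the data, but not on $\mu$ or $t$.
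\end{theorem}

\begin{remark}
The initial wet region may be any bounded open set, and $\theta_0$ need not be small. The depth decays like $(1+t)^{-2}$, and the wet region is transported by a smooth flow and grows linearly in time.
\end{remark}

\subsection{Shallow water limit}
A superscript $\mu$ denotes the solution of \eqref{WW}. A superscript $0$ denotes the smooth solution of \eqref{SV} with data $(\varphi_0,\nabla\psi_0)$ for which $\varphi^0$ and $u^0-\frac{\varkappa x}{1+t}$ have compact support in $x$, locally uniformly in $t$.

\begin{theorem}\label{thS}{\bf(Global-in-time limit)}
Under the assumptions of Theorem \ref{thG}, the solution $(\varphi^0,u^0)$ is global, and the profiles \eqref{prof} satisfy
\begin{equation}\label{rate}
\sup_{t\ge0}\Big(|\phi^\mu-\phi^0|_k+\sup_z|U^\mu-U^0|_k\Big)\le C_k\,\mu\qquad\text{for all }k\ge0,\ \mu\in(0,1].
\end{equation}
In particular, $\|h^\mu-h^0\|_{L^q}\le C\mu(1+t)^{-2+2/q}$ for $1\le q\le\infty$, and the two shorelines are within Hausdorff distance $C\mu(1+t)$ of each other.
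\end{theorem}

\begin{theorem}\label{thT}{\bf(Limit for general data)}
Let $\varkappa=0$, and suppose that $(\varphi^0,u^0)$ exists on $[0,T]$. Then there is $\mu_0>0$ such that for $\mu\le\mu_0$ one has $T^*>T$ and
$$\sup_{t\le T}\Big(|\varphi^\mu-\varphi^0|_k+\sup_z\big|u^\mu(t,\cdot,zh^\mu)-u^0\big|_k\Big)\le C_{k,T}\,\mu\qquad\text{for all }k\ge0 .$$
\end{theorem}

\begin{remark}
Smoothness of $\sqrt h$ forces the contact angle to be zero. We do not treat positive contact angles, uneven bottoms or vorticity. The global existence of $(\varphi^0,u^0)$ alone goes back to \cite{Gr,Se}.
\end{remark}

\subsection{Outline}
Section 3 rewrites \eqref{WW} as a system without negative powers of the depth and introduces the energy. Section 4 contains the uniform estimates. Theorem \ref{thL} is proved in Section 5, Theorem \ref{thG} in Section 6, and Theorems \ref{thS}--\ref{thT} in Section 7. Two appendices state the known results that we use.

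\section{Reformulation and main strategies}

\subsection{Reformulation}
Put $\lambda=1+\varkappa t$ and
\begin{equation}\label{lens}
\begin{gathered}
\tau=t/\lambda,\quad y=x/\lambda,\quad Z=\lambda^2x_3,\quad \phi=\lambda\varphi,\quad H=\phi^2,\quad P=\lambda^2p,\\
u=\varkappa y+\lambda^{-1}U,\quad w=-2\varkappa\lambda^{-3}Z+\lambda^{-4}W,\quad \sigma=\sqrt\mu\,\lambda^{-3}=\sqrt\mu\,(1-\varkappa\tau)^3 .
\end{gathered}
\end{equation}
For $\varkappa=0$ this is the identity. For $\varkappa=1$ it maps $t\in[0,\infty)$ to $\tau\in[0,1)$, and it extends to \eqref{WW} the projective transformation used by Serre \cite{Se}, which leaves \eqref{SV} invariant. From now on, horizontal derivatives are taken in $y$ and a prime means $d/d\tau$. Note that $\sigma\le1$, and that $\sigma$ and its derivatives are $O(\sqrt\mu)$.

Let $\D=\pa_\tau+U\cdot\nabla+W\pa_Z$. The accelerations in \eqref{Euler} equal $\lambda^{-3}\D U$ and $\lambda^{-6}(\D W-6\varkappa\lambda W+6\varkappa\lambda^2Z)$. Hence in $\{0<Z<H\}$,
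\begin{equation}\label{E2}
\begin{gathered}
\D U+\nabla P=0,\qquad \D(\sigma^2W)+\sigma\sigma''Z+P_Z=-1,\\
\dv U+W_Z=0,\qquad U_Z=\sigma^2\nabla W,
\end{gathered}
\end{equation}
with $W=0$ on $Z=0$, and $P=\D(H-Z)=0$ on $Z=H$.

We now set $Z=zH$ and regard all unknowns as functions on $\mathcal S$. The horizontal gradient at fixed $Z$ becomes $\nabla^*=\nabla-zH^{-1}\nabla H\,\pa_z$. For $m\in\mathbb Z$, define
\begin{equation}\label{Gm}
\G_mf=\sigma H\nabla f+\sigma\phi\nabla\phi\,(mf-2zf_z),
\end{equation}
and write $\G_m\cdot F$ for the corresponding divergence of a vector field $F$. Then $\sigma\nabla^*(\phi^mf)=\phi^{m-2}\G_mf$ on the wet set. Moreover, everywhere,
\begin{equation}\label{Gid}
\G_m(\phi^jf)=\phi^j\G_{m+j}f\quad(j\in\mathbb N),\qquad \int f\,\G_m\cdot F=-\int F\cdot\G_{-m}f\quad\text{if }f^s=0 .
\end{equation}

\emph{The potential.} The field $(U,\sigma^2W)$ is the gradient in $(y,Z)$ of $\Psi+\sigma^2H^2X$, where
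$$\Psi=\psi-\tfrac\varkappa\lambda\big(\tfrac12|x|^2-\mu h^2\big),\qquad X=\lambda^2\chi-\varkappa\lambda(1-z^2).$$
Thus $\Psi(0)=\theta_0+\varkappa\mu\varphi_0^4$, and
\begin{equation}\label{Xeq}
X_{zz}+\G_2\cdot\G_4X=-\Delta\Psi,\qquad X^s=0,\qquad X_z|_{z=0}=0 .
\end{equation}
With $\omega=X_z$, $B=\sigma W$ and $V=(U,B)$, we have
\begin{equation}\label{VX}
U=\nabla\Psi+\sigma H\G_4X,\qquad B=\sigma H\omega,\qquad \nabla\Psi=U^s+\sigma B^s\nabla H .
\end{equation}

\emph{Vertical derivatives.} Let $n=\sigma z\nabla H$, $D=\nabla^*\cdot U$ and $b=\nabla^*B$. The second line of \eqref{E2} gives $V_Z=\sigma(b,-D)$. Therefore $D=\dv U-n\cdot b$ and $b=\nabla B+nD$. Solving these relations, we get
\begin{equation}\label{Db}
\begin{gathered}
D=\frac{\dv U-n\cdot\nabla B}{1+|n|^2},\qquad b=\nabla B+nD,\\
V_Z=\sigma(b,-D),\qquad V_z=HV_Z,\qquad \omega=-\int_0^zD\,dz .
\end{gathered}
\end{equation}
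We take \eqref{Db} as the definition of $D$, $b$ and $V_Z$ on all of $\mathcal S$. The relation $\omega_z=-D$ yields
\begin{equation}\label{div}
\phi\,\omega_z+\phi\dv U-2z\nabla\phi\cdot U_z=0 .
\end{equation}
The material derivative is $\D=\pa_\tau+U\cdot\nabla+\Theta\pa_z$, where, by the kinematic condition,
\begin{equation}\label{Theta}
H\Theta=H\omega-2z\phi\,\D\phi,\qquad \Theta=\omega-z\omega^s+\sigma z\nabla H\cdot\int_z^1b\,dz .
\end{equation}
In particular, $\Theta=0$ at $z=0$ and $z=1$.

\emph{The pressure.} Integrating the vertical momentum equation from the surface gives $P=H(1-z)+\sigma\phi^3Y$, with the smooth function
$$Y=\int_z^1\big(2\sigma\omega\,\D\phi+\sigma\phi\,\D\omega+2\sigma'\phi\omega+\sigma''\ph i z\big)\,dz .$$
The evolution equations now read
\begin{equation}\label{sys}
\begin{cases}
2\phi_\tau+2U^s\cdot\nabla\phi=\phi\,\omega^s,\\[2pt]
\D U+2\phi\nabla\phi+\phi\,\G_3Y=0,\\[2pt]
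\D B+\dfrac{\sigma'}{\sigma}B+\sigma''Hz+\phi Y_z=0 .
\end{cases}
\end{equation}
Taking the divergence of the momentum equations in \eqref{E2} and multiplying by $\sigma\phi$, we obtain
\begin{equation}\label{Yeq}
Y_{zz}+\G_1\cdot(\G_3Y+2\nabla\phi)=f_P:=\phi\,(2\sigma'D-\sigma''-\sigma Q),\qquad Y^s=0,\quad Y_z|_{z=0}=0 .
\end{equation}
Here $Q=\sum_{i,j}(\pa_iU_j-n_ib_j)^2+2|b|^2+D^2\ge0$, where we used the symmetry of $\nabla^*U$. The Taylor coefficient $-\pa_3p=-P_Z$ on the surface is
$$\ta=1-\sigma\phi Y_z^s,$$
and $\eqref{sys}_2$ at $z=1$ becomes
\begin{equation}\label{surf}
U^s_\tau+U^s\cdot\nabla U^s+2\ta\phi\nabla\phi=0 .
\end{equation}

The identities \eqref{Xeq}--\eqref{surf} were derived on the wet set. By (C) they also hold in the interior of the dry set, where $Y=B=\Theta=0$. The union of these two sets is dense, so they hold everywhere.

By $\eqref{sys}_1$, the wet set is transported by $U^s$. By \eqref{surf}, a particle that starts outside a ball containing the supports of $\phi(0)$ and $\Psi(0)$ stays at rest. Hence all unknowns remain supported in that ball.

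\subsection{The $(t,\mu)$-dependent energy}
We call a solution \emph{admissible} in either of two cases:
\begin{itemize}
\item it is a regular solution, and then we put $\eta=0$;
\item $\varkappa=0$, and it is a smooth solution with $\inf\phi>0$ and $\phi-\eta,V,X,Y\in H^\infty$ for a constant $\eta\in(0,1]$.
\end{itemize}
Both kinds satisfy \eqref{Xeq}--\eqref{surf}. Set
$$\N_k=|\phi-\eta|_k+\|V\|_k .$$
For $|\alpha|=k$, we use Alinhac's good unknown \cite{Al}, in the velocity form of \cite{MR}, adapted to the variable $\phi$:
\begin{equation}\label{good}
\dot\phi=\pa^\alpha\phi,\qquad \dot V=(\dot U,\dot B)=\pa^\alpha V-2z\phi\,\dot\phi\,V_Z .
\end{equation}
The energies are
\begin{equation}\label{energy}
\begin{split}
E_k&=|\phi-\eta|_0^2+\|V\|_0^2+\sum_{|\alpha|=k}\Big(\|\dot V\|_0^2+4\int_{\R^2}\ta\,\dot\phi^2\Big),\\
\mathcal Z_k&=E_k+(1+t)^{-2}E_{k+1}+(1+t)^{-6}E_{k+2}\qquad(\varkappa=1).
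\end{split}
\end{equation}
The parameter $\mu$ enters through $B=\sqrt\mu\,\lambda^{-3}W$.

\subsection{Main strategies}
For $\sigma=0$, the system \eqref{sys} is \eqref{SV}. The first task is to keep its symmetry when $\sigma>0$. The factor $\phi^3$ in the pressure is chosen for this purpose: with it, the elliptic equation \eqref{Yeq} gives exactly the weighted bound on $Y$ that the hyperbolic estimate needs.

The second task concerns the coefficient $\sigma'/\sigma=-3/(1-\tau)$ in $\eqref{sys}_3$. It has the unfavorable sign and is not integrable. On the other hand, $B=\sigma H\omega$ gains a factor $\sigma$ at the cost of one derivative. We therefore let the highest derivatives grow like $(1+t)^3$, the rate of $\sigma^{-1}$, and recover bounds two orders below. This is the analogue of the weight $\epsilon^{1/2}$ on the highest derivative in \cite{GLZ}.

\section{Uniform energy estimates}

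In this section the solution is admissible and satisfies, on a time interval starting at $0$,
\begin{equation}\label{hyp}
\N_{10}\le M,\qquad \ta\ge\ta_0>0 .
\end{equation}
We take $k\ge10$. Constants $C$ depend on $M$, $\ta_0$ and the number of derivatives, but not on $\mu$, $\eta$ or $\tau$. The lower bound on $\ta$ is not used before Section 4.3.

\subsection{Estimates on the velocity}

\begin{lemma}\label{lV}
One has
\begin{gather*}
\|(D,b,V_z,\omega_z)\|_{k-1}+\sup_z|(V,\omega,\Theta)|_{k-1}+|\phi_\tau|_{k-1}\le C\N_k,\\
\sup_z\big(|(D,b,V_z,\Theta_z)|_8+|(D_z,b_z)|_7\big)\le C .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{Db}, $(D,b)$ is linear in $\nabla V$, with coefficients that are smooth functions of $n$. Since $H^9(\R^2)$ is an algebra, $\|V_z\|_9\le C$. Hence $\sup_z|V|_9\le\|V\|_9+\|V_z\|_9\le C$. The second line now follows from \eqref{Db} and \eqref{Theta}. With these pointwise bounds, Lemma \ref{moser} gives $\|(D,b,V_z)\|_{k-1}\le C\N_k$. The remaining bounds follow by integration in $z$, and from \eqref{Theta} and $\eqref{sys}_1$.
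\end{proof}

\subsection{Degenerate elliptic estimates}
For $Y$ with $Y^s=0$, put
$$[Y]_j=\sum_{|\alpha|\le j}\big(\|\pa^\alpha Y_z\|_0+\|\sigma H\nabla\pa^\alpha Y\|_0\big).$$
By Poincar\'e's inequality in $z$, $\|Y\|_j\le C[Y]_j$.

\begin{lemma}\label{lE}
Let $m\in\{3,4\}$, $\phi\ge0$, $\phi-\eta\in H^\infty$ and $|\phi-\eta|_{10}\le M$. Suppose that $Y,e,f\in H^\infty(\mathcal S)$ satisfy
\begin{equation}\label{ell}
Y_{zz}+\G_{m-2}\cdot(\G_mY+e)=f,\qquad Y^s=0,\qquad Y_z|_{z=0}=0 .
\end{equation}
Then, for all $j\ge0$,
$$[Y]_j+\|\G_mY\|_j\le C\big(\|(e,f)\|_j+T_j\big),$$
where $T_j=0$ for $j\le4$, and $T_j=|\phi-\eta|_{j+1}\|(e,f)\|_4$ for $j\ge5$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} $j=0$. The operators $\G_m$ and $\G_{2-m}$ equal $\G_1\pm(m-1)\sigma\phi\nabla\phi$. Testing \eqref{ell} with $Y$ and using \eqref{Gid}, we get
\begin{equation}\label{garding}
\|Y_z\|_0^2+\|\G_1Y\|_0^2=(m-1)^2\|\sigma\phi\nabla\phi\,Y\|_0^2-\int e\cdot\G_{2-m}Y-\int fY .
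\end{equation}
The left side is equivalent to $[Y]_0^2$, so $[Y]_0\le C\|\phi Y\|_0+C\|(e,f)\|_0$.

By \eqref{Gid}, $\phi^{m-1}Y$ solves \eqref{ell} with $m$ replaced by $1$ and with data $\phi^{m-1}(e,f)$. For that problem the first term on the right of \eqref{garding} is absent. Hence $\|\phi^{m-1}Y\|_0\le C\|(e,f)\|_0$. Since $\phi\le\nu+\nu^{2-m}\phi^{m-1}$ for all $\nu>0$, choosing $\nu$ small proves the case $j=0$.

\textbf{Step 2:} Induction on $j$. Let $|\alpha|=j\ge1$, $F=\G_mY+e$, and
$$\ell=\|(e,f)\|_j+T_j+[Y]_{j-1}+\|\sigma\phi\nabla^jY\|_0 .$$
In $[\pa^\alpha,\sigma H]\nabla Y$, the terms with exactly one derivative on $H$ are bounded by $C\sigma\phi|\nabla^jY|$. All other terms of $[\pa^\alpha,\G_m]Y$ contain at most $j-1$ horizontal derivatives of $Y$ or $Y_z$, and at most $j+1$ derivatives of $\phi$. For $j\le4$ the derivatives of $\phi$ are bounded. For $j\ge5$ we use Lemma \ref{moser} for each $z$, the embedding $H^2\subset L^\infty$, and the case $j=4$. In both cases,
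$$\|[\pa^\alpha,\G_m]Y\|_0\le C\ell,\qquad \|F\|_{j-1}\le C\ell,\qquad \|F\|_j\le C([Y]_j+\ell).$$
The commutator with $F$ splits in the same way. We integrate its $z$-derivative by parts; no boundary term appears, because of the factor $z$ and because $Y^s=0$. This gives
$$\Big|\int\pa^\alpha Y\,[\pa^\alpha,\G_{m-2}]\cdot F\Big|\le C\|F\|_j\|\sigma\phi\nabla^jY\|_0+C\ell\,[Y]_j .$$
The function $\pa^\alpha Y$ solves \eqref{ell} with data $\pa^\alpha e+[\pa^\alpha,\G_m]Y$ and $\pa^\alpha f-[\pa^\alpha,\G_{m-2}]\cdot F$. So \eqref{garding} yields $[Y]_j^2\le C\ell([Y]_j+\ell)$, that is, $[Y]_j\le C\ell$.

Finally, a horizontal integration by parts gives
$$\|\sigma\phi\nabla^jY\|_0^2\le C\|Y\|_{j-1}\big(\|\sigma H\nabla^{j+1}Y\|_0+\|Y\|_j\big)\le C[Y]_{j-1}[Y]_j .$$
Young's inequality and the induction hypothesis finish the proof.
\end{proof}

\begin{lemma}\label{lP}
One has
\begin{gather*}
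[Y]_{k-1}+\|\G_3Y\|_{k-1}+\|V_\tau\|_{k-1}\le C\N_k,\\
\sup_z\big(|(Y,Y_z)|_7+|Y_{zz}|_5+|V_\tau|_6+|\pa_\tau Y_z|_4\big)\le C .
\end{gather*}
In particular, $|\ta-1|\le C\phi$ and $|\nabla\ta|+|\ta_\tau|\le C$ pointwise.
\end{lemma}

\begin{proof}
Recall that $\sigma'=\sigma''=0$ if $\eta>0$. By Lemma \ref{lV}, $\|f_P\|_{k-1}\le C\N_k$. Lemma \ref{lE} with $m=3$ and $e=2\nabla\phi$ bounds $[Y]_{k-1}$ and $\|\G_3Y\|_{k-1}$. The bound on $\|V_\tau\|_{k-1}$ follows from \eqref{sys}, since $\sigma'B/\sigma=\sigma'H\omega$.

Expanding \eqref{Yeq} gives
\begin{equation}\label{Yzz}
(1+|n|^2)Y_{zz}=f_P-2\G_1\cdot\nabla\phi+\mathcal L(Y,\nabla Y,\nabla^2Y,Y_z,\nabla Y_z),
\end{equation}
where $\mathcal L$ is linear, with coefficients polynomial in $\sigma,z,\phi,\nabla\phi,\nabla^2\phi$. So $\|Y_{zz}\|_7\le C$, and therefore $\sup_z|(Y,Y_z)|_7\le C$. Using \eqref{Yzz} again, and then \eqref{sys}, we bound $Y_{zz}$ and $V_\tau$.

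Let $\G_m'$ be the operator obtained by differentiating the coefficients of $\G_m$ in $\tau$. Then $Y_\tau$ solves \eqref{ell} with $m=3$ and
$$e=2\nabla\phi_\tau+\G_3'Y,\qquad f=\pa_\tau f_P-\G_1'\cdot(\G_3Y+2\nabla\phi).$$
The bounds already obtained give $\|(e,f)\|_6\le C$, so $[Y_\tau]_6\le C$. Differentiating \eqref{Yzz} in $\tau$ gives $\|\pa_\tau Y_{zz}\|_4\le C$. Hence $\sup_z|\pa_\tau Y_z|_4\le C$.
\end{proof}

\subsection{The energy inequality}
By \eqref{hyp}, Lemmas \ref{lV} and \ref{lP}, and interpolation, $C^{-1}\N_k^2\le E_k\le C\N_k^2$.

\begin{proposition}\label{pE}
For $k\ge10$,
\begin{equation}\label{Ek}
\frac{d}{d\tau}E_k\le CE_k+\min\Big\{2\frac{|\sigma'|}{\sigma}E_k,\ C|\sigma'|\,E_k^{1/2}E_{k+1}^{1/2}\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $|\alpha|=k$. We write $\Rem$ for any function whose $L^2$ norm, on $\mathcal S$ or on $\R^2$, is at most $C\N_k$. By Lemmas \ref{lV} and \ref{lP}, the functions
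$$\phi,\quad V,\quad \D\phi,\quad V_z,\quad \omega,\quad \omega_z,\quad \Theta,\quad Y,\quad Y_z,\quad \G_3Y,\quad U^s,\quad \omega^s$$
are bounded together with two horizontal derivatives. Their derivatives of orders $1$ to $k-1$ are $\Rem$. So are $\nabla^k\phi$, $\nabla^kV$ and $\sigma H\nabla^kY$.

We use the following rule. \emph{A product of horizontal derivatives of these functions, of total order between $1$ and $k+1$, is $\Rem$ if each differentiated factor is $\Rem$.} This is clear if at most one factor has order above two. Otherwise it follows from Lemma \ref{moser}, applied to the second derivatives of those factors.

\textbf{Step 1:} The transport terms. By the rule and \eqref{Db},
$$\pa^\alpha\D V=\D\pa^\alpha V+(H\pa^\alpha\Theta)V_Z+\Rem .$$
The first identity in \eqref{Theta} gives
$$H\pa^\alpha\Theta=\sigma^{-1}\pa^\alpha B-2z\phi\,\D\dot\phi+\Rem .$$
Since $|V_Z|\le C\sigma$, we have $\sigma^{-1}\pa^\alpha B\,V_Z=\Rem$. Also, $\D(z\phi V_Z)$ is bounded by Lemmas \ref{lV} and \ref{lP}. Hence
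\begin{equation}\label{s1}
\pa^\alpha\D V=\D\dot V+\Rem .
\end{equation}

\textbf{Step 2:} The pressure terms. Let $K=3Y-2zY_z$, and define
$$\fp=(2+\sigma\phi K)\dot\phi+\sigma H\pa^\alpha Y,\qquad \fq=\phi\,\pa^\alpha Y_z+K_z\dot\phi .$$
Then
\begin{equation}\label{pq}
\fp=\Rem,\qquad \fp_z=\sigma\phi\,\fq,\qquad \fp^s=2\ta\dot\phi .
\end{equation}
We have $\pa^\alpha(\phi\G_3Y)=\phi\,\pa^\alpha(\sigma H\nabla Y+\sigma\phi\nabla\phi\,K)+\Rem$. When exactly one derivative falls on $H$, the resulting term is bounded by $C\sigma H|\nabla^kY|$, so it is $\Rem$. The same holds for $\sigma H\nabla\phi\,\pa^\alpha Y$. Thus
\begin{equation*}
\begin{split}
\pa^\alpha(2\phi\nabla\phi+\phi\G_3Y)&=\phi(2+\sigma\phi K)\nabla\dot\phi+\sigma\phi H\nabla\pa^\alpha Y-2\sigma zH\nabla\phi\,\pa^\alpha Y_z+\Rem\\
&=\phi\nabla\fp-2z\nabla\phi\,\fp_z+\Rem .
\end{split}
\end{equation*}
Similarly, $\pa^\alpha(\phi Y_z)=\fq+\Rem$. Moreover, $\frac{\sigma'}\sigma(\pa^\alpha B-\dot B)=-2\sigma'z\phi\dot\phi D=\Rem$. With \eqref{s1}, the system \eqref{sys} gives
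\begin{equation}\label{s2}
\D\dot U+\phi\nabla\fp-2z\nabla\phi\,\fp_z=\Rem,\qquad \D\dot B+\frac{\sigma'}\sigma\dot B+\fq=\Rem .
\end{equation}

\textbf{Step 3:} The constraints. Leibniz' rule for $B=\sigma\phi^2\omega$ gives
\begin{equation}\label{Bdot}
\dot B=\sigma(\phi\,\fw+\fr),\qquad \fw=\phi\,\pa^\alpha\omega+\fw_1,
\end{equation}
where
$$\fw_1=2\dot\phi\,(\omega+zD)+2\sum_{|\beta|=1}\binom\alpha\beta\pa^\beta\phi\,\pa^{\alpha-\beta}\omega .$$
Here $\fr$ is a linear combination of products $\pa^{\beta_1}\phi\,\pa^{\beta_2}\phi\,\pa^{\beta_3}\omega$ of total order $k$, with $|\beta_1|,|\beta_2|\le k-1$ and $|\beta_3|\le k-2$. By the rule,
\begin{equation}\label{rH1}
\|\fr\|_1\le C\N_k .
\end{equation}
Also $\pa_z\fw_1=\Rem$ and $\fw_1^s=\Rem$, and $\fw$ vanishes at $z=0$.

Applying $\pa^\alpha$ to \eqref{div} gives
$$\phi\,\pa^\alpha\omega_z+\phi\dv\pa^\alpha U-2z\nabla\phi\cdot\pa^\alpha U_z-2z\nabla\dot\phi\cdot U_z=\Rem .$$
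By \eqref{good} and $U_z=HU_Z$, the second and fourth terms add up to $\phi\dv\dot U+\Rem$. Also $\dot U_z=\pa^\alpha U_z+\Rem$. Therefore
\begin{equation}\label{s3}
\fw_z+\phi\dv\dot U-2z\nabla\phi\cdot\dot U_z=\Rem .
\end{equation}
Applying $\pa^\alpha$ to $\eqref{sys}_1$, and using $\dot U^s=\pa^\alpha U^s+\Rem$, we get
\begin{equation}\label{s4}
\fw^s-2\nabla\phi\cdot\dot U^s=2(\pa_\tau+U^s\cdot\nabla)\dot\phi+\Rem\qquad\text{on }\R^2 .
\end{equation}

\textbf{Step 4:} The energy identity. We multiply \eqref{s2} by $\dot V$ and integrate. Since $\Theta$ vanishes at $z=0,1$ and $\dv U+\Theta_z$ is bounded,
$$\int\dot V\cdot\D\dot V=\frac12\frac d{d\tau}\|\dot V\|_0^2+O(\N_k^2).$$
By \eqref{pq} and \eqref{Bdot},
$$\int\dot B\fq=\int\fw\,\fp_z+\sigma\int\fr\,\fq .$$
In the last integral we move one horizontal derivative from $\pa^\alpha Y_z$ to $\phi\fr$. By \eqref{rH1} and Lemma \ref{lP}, it is $O(\N_k^2)$. The remaining pressure terms are
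\begin{equation*}
\begin{split}
\int\dot U\cdot(\phi\nabla\fp-2z\nabla\phi\,\fp_z)+\int\fw\,\fp_z
={}&\int_{\R^2}\fp^s\,(\fw^s-2\nabla\phi\cdot\dot U^s)\\
&-\int\fp\,\big(\fw_z+\phi\dv\dot U-2z\nabla\phi\cdot\dot U_z-\nabla\phi\cdot\dot U\big).
\end{split}
\end{equation*}
The integral over $\mathcal S$ on the right is $O(\N_k^2)$, by \eqref{pq} and \eqref{s3}. By \eqref{pq}, \eqref{s4} and Lemma \ref{lP}, the surface integral equals $2\frac d{d\tau}\int_{\R^2}\ta\dot\phi^2+O(\N_k^2)$. Hence
\begin{equation}\label{ident}
\frac d{d\tau}\Big(\|\dot V\|_0^2+4\int_{\R^2}\ta\dot\phi^2\Big)\le C\N_k^2+2\frac{|\sigma'|}\sigma\|\dot B\|_0^2 .
\end{equation}
The time derivative of $|\phi-\eta|_0^2+\|V\|_0^2$ is at most $C\N_k^2$, by Lemmas \ref{lV} and \ref{lP}. Finally, $\sum_\alpha\|\dot B\|_0^2\le E_k$, and $B=\sigma H\omega$ gives $\|\dot B\|_0\le C\sigma\N_{k+1}$. Summing \eqref{ident} over $\alpha$ proves \eqref{Ek}.
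\end{proof}

\begin{proposition}\label{pN}
Under \eqref{hyp}, for all $k\ge10$,
$$\N_k(\tau)\le Ce^{C\tau}\N_k(0)\quad\text{if }\varkappa=0,\qquad \N_k(\tau)\le C\N_{k+2}(0)\quad\text{if }\varkappa=1 .$$
On bounded $\tau$-intervals, all derivatives of $\phi,V,X,Y$ in $(\tau,y,z)$ are then bounded, uniformly in $\mu$ and $\eta$, in terms of the initial norms.
\end{proposition}

\begin{proof}
For $\varkappa=0$, $\sigma'=0$ and Gronwall's inequality applies. For $\varkappa=1$, we have $(1+t)^{-1}=1-\tau$, $|\sigma'|/\sigma=3/(1-\tau)$ and $|\sigma'|\le3(1-\tau)^2$. The first alternative in \eqref{Ek} gives
$$\frac d{d\tau}\big((1-\tau)^6E_{k+2}\big)\le C(1-\tau)^6E_{k+2}.$$
The second alternative gives
\begin{gather*}
\frac d{d\tau}\big((1-\tau)^2E_{k+1}\big)\le C\mathcal Z_k+C(1-\tau)^4E_{k+1}^{1/2}E_{k+2}^{1/2}\le C\mathcal Z_k,\\
\frac d{d\tau}E_k\le CE_k+C(1-\tau)^2E_k^{1/2}E_{k+1}^{1/2}\le C\mathcal Z_k .
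\end{gather*}
Thus $\mathcal Z_k'\le C\mathcal Z_k$, and $\tau<1$ gives the claim.

Derivatives in $z$ are bounded inductively by \eqref{Db}, \eqref{Yzz} and $X=-\int_z^1\omega\,dz$. Derivatives in $\tau$ are bounded by \eqref{sys} and by differentiating \eqref{Yeq}, as in Lemma \ref{lP}.
\end{proof}

\section{Local well-posedness}

\subsection{The sign of the Taylor coefficient}
The following maximum principle argument is that of \cite{Wu99,La05}.

\begin{lemma}\label{lT}
Let $\sigma=\sqrt\mu$ be constant, let $0\le\phi\in C_c^\infty$, and let $Y$ be a smooth solution of \eqref{Yeq} with $Q\ge0$. Then $\inf\ta>0$.
\end{lemma}

\begin{proof}
In the bounded domain $\{0<Z<H\}$, the function $P=H(1-z)+\sigma\phi^3Y$ satisfies $\Delta P+\mu^{-1}P_{ZZ}=-Q\le0$. It is continuous up to the boundary and vanishes on the surface and on the shoreline. On the wet part of the bottom $P_Z=-1$, so no minimum lies there and $P$ is not constant on any component. Hence $P>0$ inside, and Hopf's lemma gives $\ta>0$ where $\phi>0$. Since $\ta$ is continuous and equals $1$ where $\phi=0$, the claim follows.
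\end{proof}

Applied in the original variables, this shows that $\ta$ has a positive lower bound for every regular solution on a compact time interval.

\subsection{Proof of Theorem \ref{thL}}
\textbf{Step 1:} Existence for $\varkappa=0$. For $\eta\in(0,1]$, let $(\phi^\eta,V^\eta)$ be the maximal smooth solution given by Proposition \ref{known} with data $((\varphi_0+\eta)^2,\psi_0)$. It is admissible. By Lemma \ref{lE} with $m=4$ and \eqref{VX}, each $\N_k^\eta(0)$ is bounded uniformly in $\eta$.

Along a sequence $\eta\to0$, the functions $X^\eta(0)$ and $Y^\eta(0)$ converge locally with all derivatives, and the limit satisfies the assumptions of Lemma \ref{lT}. Outside the support of $\varphi_0$ we have $|\ta^\eta(0)-1|\le C\eta$. Hence $\ta^\eta(0)\ge2\ta_0$ for some $\ta_0>0$ and all small $\eta$ in the sequence.

Take $M=1+\sup_\eta\N_{10}^\eta(0)$. While \eqref{hyp} holds and $t\le1$, Proposition \ref{pN} bounds every $\N_k$. Lemmas \ref{lV} and \ref{lP} then give $|\phi_t|_{10}+\|V_t\|_{10}\le C$ and $|\ta_t|\le C$. So \eqref{hyp} cannot fail before a time $T>0$ that is independent of $\eta$.

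Up to that time, $\phi^\eta\ge\eta e^{-Ct}$ by $\eqref{sys}_1$. The Bernoulli condition in \eqref{WW} reads
\begin{equation}\label{bern}
\psi_t+H+\tfrac12|V^s|^2-\sigma B^sH_t=0,
\end{equation}
so $\psi^\eta+\eta^2t$ is bounded in every $H^k$. Hence Proposition \ref{known} continues the solution to $[0,T]$.

By Proposition \ref{pN}, a subsequence of $(\phi^\eta,\psi^\eta,X^\eta,Y^\eta)$ converges locally with all derivatives. The limit satisfies \eqref{Xeq}--\eqref{surf} and \eqref{bern}. On the wet set, \eqref{Xeq}, $\eqref{sys}_1$ and \eqref{bern} are the equations \eqref{WW}. In the interior of the dry set they reduce to (C). Property (A) follows from the last paragraph of Section 3.1.

\textbf{Step 2:} Existence for $\varkappa=1$. Let $t_0\ge0$ be the initial time, and suppose that $\varphi=0$ and $\psi=\frac{|x|^2}{2(1+t_0)}$ for $|x|\ge R$ at that time. We cut off $\psi$ outside $\{|x|\le R+3\}$ and apply Step 1. For a short time, the region $\{|x|>R+1\}$ stays dry. By (C) and the method of characteristics, $\psi=\frac{|x|^2}{2(1+t)}$ on $\{R+1<|x|<R+2\}$. We use this formula, and the corresponding $\chi$, for all $|x|>R+1$. The result is a regular solution.

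\textbf{Step 3:} Uniqueness. Take two regular solutions on $[0,T]$ with the same data. Let $\delta$ denote their difference, and mark the second solution by a subscript $2$. By Lemma \ref{lE} and \eqref{VX}, $\delta V(0)=0$. Fix $k=10$ and put $\N^\delta=|\delta\phi|_k+\|\delta V\|_k$. Constants may now depend on any number of derivatives of both solutions.

By \eqref{Db}, \eqref{Theta} and $\eqref{sys}_1$, the first line of Lemma \ref{lV} holds for the differences, with $\N^\delta$ in place of $\N_k$. The function $\delta Y$ solves \eqref{ell}, with the coefficients of the first solution and with
$$e=2\nabla\delta\phi+(\delta\G_3)Y_2,\qquad f=\delta f_P-(\delta\G_1)\cdot(\G_3Y+2\nabla\phi)_2 .$$
Here $\|(e,f)\|_{k-1}\le C\N^\delta$. So the first line of Lemma \ref{lP} also holds for the differences.

For any two of the quantities in the proof of Proposition \ref{pE},
$$\delta(fg)=f\,\delta g+g\,\delta f-\delta f\,\delta g,\qquad \|\delta f\,\delta g\|_{k+1}\le C\N^\delta .$$
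The inequality holds because, in each term of the Leibniz expansion, one factor carries at most five derivatives and the other factor is bounded. Thus, up to such terms, $\pa^\alpha\delta$ obeys Leibniz' rule with coefficients from the first solution.

Define $\dot\phi,\dot V,\fp,\fq,\fw$ by the previous formulas, with $\pa^\alpha\delta$ in place of $\pa^\alpha$ and $\pa^{\alpha-\beta}\delta\omega$ in place of $\pa^{\alpha-\beta}\omega$. Then \eqref{s1}--\eqref{s4} hold with remainders bounded by $C\N^\delta$; the quadratic terms in $\delta B$ are included in $\fr$. Since $\sigma'/\sigma$ is bounded on $[0,T]$ and $\inf\ta>0$, Step 4 of that proof and Gronwall's inequality give $\N^\delta=0$. By \eqref{Db}, \eqref{VX} and (A), the two solutions coincide.\qed

\begin{lemma}\label{cont}
If \eqref{hyp} holds on $[0,T^*)$, then $T^*=\infty$.
\end{lemma}

\begin{proof}
Suppose $T^*<\infty$. By Proposition \ref{pN} and the support property, the solution extends smoothly to $t=T^*$. Steps 1 and 2 restart it from that time. The function $X$ and all time derivatives are determined by $(\phi,\Psi)$ through the equations, by Lemma \ref{lE}. So the two pieces join smoothly, which contradicts maximality.
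\end{proof}

\section{Global-in-time uniform estimates}

We prove Theorem \ref{thG}. Let $\widehat U$ solve
$$\widehat U_\tau+\widehat U\cdot\nabla\widehat U=0,\qquad \widehat U(0)=\nabla\theta_0 .$$
Its characteristic map $y\mapsto(1-\tau)y+\tau\nabla\psi_0(y)$ is the gradient of a uniformly convex function for $0\le\tau\le1$, by $(\rm A_1)$. So $\widehat U$ is smooth and compactly supported on $[0,1]\times\R^2$. Put
$$M=2+\sup_{\tau\le1}|\widehat U|_{10},\qquad \ta_0=\tfrac12,\qquad \epsilon=|\varphi_0|_{20}\le1 .$$
Until Step 3, constants depend only on $\psi_0$.

\textbf{Step 1:} The initial time. Lemma \ref{lE}, \eqref{VX} and $\Psi(0)=\theta_0+\mu\varphi_0^4$ give
$$\N_{15}(0)\le C,\qquad \|V(0)-(\nabla\theta_0,0)\|_{10}+|U^s(0)-\nabla\theta_0|_{10}\le C\epsilon^2 .$$
By Lemma \ref{lP}, $\ta(0)\ge1-C\epsilon$. So for small $\epsilon$, \eqref{hyp} holds with strict inequalities at $\tau=0$.

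\textbf{Step 2:} The bootstrap. Consider an interval $[0,\tau_1]$ on which \eqref{hyp} holds. Proposition \ref{pN} gives $\N_{13}\le C$ there. By Lemmas \ref{lV} and \ref{lP} and by \eqref{Yzz},
$$|U^s|_{12}+|\omega^s|_{12}+|\ta-1|_{10}\le C .$$
We view $\eqref{sys}_1$ as a linear transport equation for $\phi$. Since $\tau_1<1$, it gives $|\phi|_{11}\le C\epsilon$. By \eqref{surf},
$$(\pa_\tau+U^s\cdot\nabla)(U^s-\widehat U)+(U^s-\widehat U)\cdot\nabla\widehat U=-2\ta\phi\nabla\phi .$$
The right side is $O(\epsilon^2)$ in $H^{10}$, so $|U^s-\widehat U|_{10}\le C\epsilon^2$. Next, $U-U^s=-\sigma H\int_z^1b\,dz$ and $B=\sigma H\omega$ are $O(\epsilon^2)$ in $\|\cdot\|_{10}$. Hence
$$\N_{10}\le M-2+C\epsilon,\qquad \ta\ge1-C\epsilon\qquad\text{on }[0,\tau_1].$$
If $\epsilon\le\epsilon_0(\psi_0)$, this strictly improves \eqref{hyp}. By continuity, \eqref{hyp} holds on the whole maximal interval, and Lemma \ref{cont} gives $T^*=\infty$.

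\textbf{Step 3:} Large time behavior. By Lemma \ref{lE}, each $\N_k(0)$ is bounded uniformly in $\mu$. So Proposition \ref{pN} bounds every $\N_k$ on $[0,1)$, uniformly in $\mu$. Lemma \ref{lV} then bounds $\sup_z|U|_k$ and $|\phi_\tau|_k$. Hence $\phi$ has a limit $\phi_\infty$ as $\tau\to1$, with
$$|\phi-\phi_\infty|_k\le C_k(1-\tau)=C_k(1+t)^{-1}.$$
This proves \eqref{unif}.\qed

\section{The shallow water limit}

\begin{lemma}\label{lC}
Consider regular solutions with fixed data \eqref{data}. Suppose that on a bounded $\tau$-interval starting at $0$ they satisfy \eqref{hyp} uniformly in $\mu$. Then, for every $k$,
$$\sup_z|U-U^s|_k+|\ta-1|_k+|U^s(0)-\nabla\theta_0|_k\le C_k\mu,\qquad \sup_z|B|_k\le C_k\sqrt\mu .$$
Moreover, $(\phi,U^s)$ solves \eqref{SV}, in the variables $(\tau,y)$, up to errors bounded by $C_k\mu$ in $H^k$.
\end{lemma}

\begin{proof}
By Proposition \ref{pN}, all derivatives of the unknowns are bounded uniformly in $\mu$, and their supports lie in a fixed ball. All estimates below hold in every $H^k$, uniformly in $z$.

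The quantities $B=\sigma H\omega$, $n$ and $b=\nabla B+nD$ are $O(\sqrt\mu)$. So $U^s-U=\sigma H\int_z^1b\,dz=O(\mu)$, and
$$\omega^s+\dv U^s=\int_0^1\big(\dv(U^s-U)+n\cdot b\big)\,dz=O(\mu).$$
In \eqref{Yeq}, both $f_P$ and the coefficients of $\G_1$ are $O(\sqrt\mu)$. Thus $Y_z^s=\int_0^1Y_{zz}\,dz=O(\sqrt\mu)$, and $\ta-1=O(\mu)$. Inserting these bounds in $\eqref{sys}_1$ and \eqref{surf} proves the last claim. Finally, by \eqref{VX},
$$U^s(0)-\nabla\theta_0=\varkappa\mu\nabla\varphi_0^4-(\sigma B^s\nabla H)(0)=O(\mu).$$
\end{proof}

\subsection{Proof of Theorem \ref{thS}}
By Section 6, Lemma \ref{lC} applies on $0\le\tau<1$. Let $0<\mu'\le\mu\le1$. We apply the stability estimate of Lemma \ref{stab} to $(\phi^\mu,U^{\mu,s})$ and $(\phi^{\mu'},U^{\mu',s})$. Since the $\tau$-interval has length one,
$$\sup_{\tau<1}\big(|\phi^\mu-\phi^{\mu'}|_k+|U^{\mu,s}-U^{\mu',s}|_k\big)\le C_k\mu .$$
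So the family converges as $\mu'\to0$, in every $H^k$ and uniformly in $\tau$. The limit is a smooth, compactly supported solution of \eqref{SV} on $[0,1)$ with data $(\varphi_0,\nabla\theta_0)$, and it is unique by Lemma \ref{stab}. By the invariance of \eqref{SV} under \eqref{lens}, it is the profile $(\phi^0,U^0)$ of the global solution $(\varphi^0,u^0)$. Together with $U^\mu-U^{\mu,s}=O(\mu)$, this proves \eqref{rate}.

The $L^q$ bounds follow from $h=(1+t)^{-2}\phi^2$ and the support property. In the variable $y$, the two shorelines are the images of the initial shoreline under the flows of $U^{\mu,s}$ and $U^0$. By \eqref{rate}, these flows differ by $O(\mu)$ for $\tau<1$. Multiplying by $1+t$ gives the last claim.\qed

\subsection{Proof of Theorem \ref{thT}}
Put $M=2+\sup_{t\le T}(|\varphi^0|_{10}+|u^0|_{10})$ and $\ta_0=\frac12$. At $t=0$, Lemma \ref{lE}, \eqref{VX} and \eqref{Yeq} show that \eqref{hyp} holds strictly for small $\mu$. On any interval $[0,t_1]\subset[0,T]$ on which \eqref{hyp} holds, Lemmas \ref{lC} and \ref{stab} give
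$$|\varphi^\mu-\varphi^0|_k+\sup_z|U^\mu-u^0|_k\le C_{k,T}\,\mu .$$
Therefore $\N_{10}\le M-2+C\sqrt\mu$ and $\ta\ge1-C\mu$ on that interval. For $\mu\le\mu_0$ this strictly improves \eqref{hyp}. By continuity and Lemma \ref{cont}, $T^*>T$, and the estimate holds on $[0,T]$.\qed

\appendix

\section{Well-posedness away from dry regions}

We use the following consequence of the local theory of Lannes \cite{La05}; see also \cite{ABZ14,La13}. Over a flat bottom the Taylor sign condition holds automatically \cite{La05}. Higher regularity persists on a common time interval by the tame estimates of \cite{ABZ18}.

\begin{proposition}\label{known}
Let $\mu>0$ and $\bar h>0$. Suppose that $h_0-\bar h,\ \psi_0\in H^\infty(\R^2)$ and $\inf h_0>0$. Then there are $T>0$ and a unique solution of \eqref{WW} with these data such that $\inf h>0$ and
$$(h-\bar h,\ \psi+\bar ht)\in C^\infty([0,T];H^\infty(\R^2)).$$
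Its velocity belongs to $H^\infty$ in the fluid domain.
\end{proposition}

\section{Useful lemmas}

Both statements are classical; see \cite[Chapter 2]{Ma}.

\begin{lemma}\label{moser}
If $|\beta_1|+\dots+|\beta_r|=j\ge1$, then
$$\Big\|\prod_{i=1}^r\pa^{\beta_i}f_i\Big\|_{L^2(\R^2)}\le C\sum_{i=1}^r\|\nabla^jf_i\|_{L^2}\prod_{l\ne i}\|f_l\|_{L^\infty}.$$
In particular, $\|\nabla^jG(f)\|_{L^2}\le C(G,j,\|f\|_{L^\infty})\|\nabla^jf\|_{L^2}$ for smooth $G$.
\end{lemma}

\begin{lemma}\label{stab}
Let $k\ge3$. Suppose that two pairs $(\varphi,u)$ are bounded in $C([0,T];H^{k+1})$ and solve \eqref{SV} up to errors of size $\nu$ in $L^\infty(0,T;H^k)$. If their initial values differ by at most $\nu$ in $H^k$, then they differ by at most $C\nu$ in $C([0,T];H^k)$. The constant depends only on $k$, $T$ and the $H^{k+1}$ bound.
\end{lemma}

\end{document}
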